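\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\demo}[1]{\par\smallskip\noindent{\bf #1:}}
\newcommand{\qed}{\ \hfill$\square$\par\medskip}

\title{On the realization of doubling measures as harmonic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every doubling probability measure on a uniformly perfect compact
pseudo-metric space is a harmonic measure. More precisely, the space has a
quasisymmetric copy in some $\rr^n$ whose harmonic measure, for the ordinary
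Laplacian, is exactly the given measure. The copy is Ahlfors regular, and our
bound for $n$ is sharp in general.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on a compact metric space $X$, and consider
the two-sided estimate
\begin{equation}\label{two}
C^{-1}k^t\mu(B(x,R))\le\mu(B(x,kR))\le Ck^s\mu(B(x,R)),\qquad 0<R\le kR\le1 .
\end{equation}
The right inequality says that $\mu$ is doubling. Volberg and Konyagin
(\cite{VK}) obtained it for every $s$ above the upper dimension of $X$. Bylund
and Gudayol (\cite{BG}) obtained both inequalities at once, for every $t$ below
the lower dimension, and they allowed $X$ to be a pseudo-metric space. These
measures are built by hand, by moving mass between the points of finer and
finer nets.

Potential theory supplies such measures without any construction. The harmonic
measure of a uniform domain with the capacity density condition is doubling
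(\cite{JK}, \cite{AH}), and it satisfies (\ref{two}) with some $t>0$. One may
then ask for a converse. Which spaces, with which measures, occur as a boundary
with its harmonic measure?

Much of what is known suggests that harmonic measures are very special. In the
plane they have dimension at most one (\cite{JW}). Their dimension is smaller
than that of the boundary for self-similar Cantor sets such as the four corner
set (\cite{Ca}), and for Ahlfors regular sets of dimension greater than $n-1$
in $\rr^n$ (\cite{Az}). This is called dimension drop. Volberg (\cite{Vo})
conjectured that harmonic measure is never comparable to Hausdorff measure on a
planar Ahlfors regular set of dimension less than one.

There are two kinds of results in the other direction. In the first, one
changes the operator. By the Beurling--Ahlfors extension, every doubling
measure on the circle is the elliptic measure of some operator in the disc
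(\cite{BA}, \cite{CFK}). David and Mayboroda (\cite{DM}) and Perstneva
(\cite{Pe}) found scalar coefficients adapted to the Hausdorff measure of the
four corner set and of some snowflakes. In the second, one keeps the Laplacian
and moves the set. David, Jeznach and Julia (\cite{DJJ}) disproved Volberg's
conjecture by perturbing a self-similar Cantor set of small dimension. For
$n\ge3$ they gave examples of dimension slightly above $n-2$, built from a
linear Cantor set and a sphere. Cai, Jeznach and Tolsa (\cite{CJT}) recently
reached every dimension in $(0,1)$ in the plane. These two papers are the
closest to ours. Each of them realizes the natural measure of a particular set
of Cantor type.

We show here that the Laplacian realizes all spaces and all measures. If $\mu$
satisfies (\ref{two}) with $t>0$, and $n>\max(2s,s+2)$, then $X$ has a
quasisymmetric embedding in $\rr^n$ which carries $\mu$ exactly to harmonic
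measure. The embedding can be taken uniformly close to any continuous map. Its
image is Ahlfors regular and has no dimension drop, whatever the topology of
$X$ is. The same holds for any given symmetric, uniformly elliptic operator in
divergence form. Up to quasisymmetry, then, the measures of \cite{BG} with
$t>0$ are precisely the harmonic measures of uniform domains with the capacity
density condition.

The proof has a geometric part and an analytic part. The geometric part is an
embedding of Assouad's type (\cite{As}), built one scale at a time. The image
must have codimension less than two, and we must be free to choose its local
size as we go. We use random perturbations and the Lov\'asz local lemma, as
Gupta, Krauthgamer and Lee (\cite{GKL}) and Naor and Neiman (\cite{NN}) did for
doubling spaces. The plan of spreading a map first and putting it in general
position afterwards comes from Gromov and Guth (\cite{GG}). The analytic part
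chooses the local sizes so that the potential of $\mu$ becomes constant.
Correcting the potential scale by scale is the idea of \cite{DJJ}, where the
effect of each correction is computed. For a general space we know this effect
only up to a large factor. We overcome this by spreading each correction over
many scales.

\section{Definitions and statements of results}

Throughout, $(X,d)$ is compact and has diameter $1$, balls are open, and $\mu$
is a Borel probability measure on $X$. We write $f_*\mu$ for the image of $\mu$
under $f$. Except in Corollary \ref{char}, $d$ is a metric. There it is a
pseudo-metric in the sense of \cite{BG}, so that the triangle inequality holds
only up to a constant factor, and balls are assumed to be Borel sets.

\begin{definition}
We write $\mu\in U_s$ if the right inequality in (\ref{two}) holds for all
$x\in X$, and $\mu\in L_t$ if the left one does. If $\mu(B(x,r))\approx r^s$
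for $x\in X$ and $0<r\le1$, then $\mu$ is an $s$-measure and $X$ is an $s$-set,
or an Ahlfors regular set of dimension $s$.
\end{definition}

If $\mu\in U_s\cap L_t$, the bound $1$ on the radii may be replaced by any
other, at the cost of the constant. An $s$-measure is comparable to the
Hausdorff measure ${\cal H}^s$.

Let $N(x,R,k)$ be the largest cardinality of an $R$-separated subset of
$B(x,kR)$. The upper dimension $\Upsilon(X)$ is the infimum of the $s$ such
that $N(x,R,k)\le Ck^s$ for $0<R\le kR\le1$. The lower dimension $\Lambda(X)$
is the supremum of the $t$ such that $N(x,R,k)\ge ck^t$ in the same range.

\begin{theorem}[Bylund--Gudayol]\label{BGthm}
If $0\le t<\Lambda(X)$ and $\Upsilon(X)<s$, then $X$ carries a measure in
$U_s\cap L_t$.
\end{theorem}

\begin{definition}
An embedding $f:X\to\rr^n$ is quasisymmetric if there is a homeomorphism
$\Theta$ of $[0,\infty)$ such that, for $x\ne z$,
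$$
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\Theta\left(\frac{d(x,y)}{d(x,z)}\right).
$$
Quasisymmetric maps into other spaces are defined in the same way.
\end{definition}

\begin{definition}\label{nagata}
The Nagata dimension $\dim_NX$ is the least integer $\ell$ for which there is
$c_0\in(0,1]$ with the following property. For every $r>0$, $X$ has a cover by
sets of diameter at most $r$ such that each ball of radius $c_0r$ meets at most
$\ell+1$ of them.
\end{definition}

The Nagata dimension is a quasisymmetric invariant (\cite{LS}), and
$\dim_NX\le\Upsilon(X)$ (\cite{LR}). In particular $\dim_NX\le s$ if $X$
carries a measure in $U_s$.

\subsection*{Harmonic measure}

Let $n\ge3$ and ${\cal L}=-\operatorname{div}{\cal A}\nabla$, where ${\cal A}$
is a real, symmetric, bounded, measurable and uniformly elliptic matrix on
$\rr^n$. The main case is the Laplacian. The fundamental solution $\Gamma$ of
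${\cal L}$ is symmetric and satisfies $\Gamma(y,z)\approx|y-z|^{2-n}$
(\cite{LSW}). We put $\Gamma(y,\infty)=1$.

Let $\Omega$ be a domain whose boundary $Y$ is compact and has positive
capacity. For $p\in\Omega$ we denote by $\omega^p$ the harmonic measure of
$\Omega$ for ${\cal L}$ with pole $p$, normalized to have mass one. If $\Omega$
is unbounded we allow $p=\infty$, and $\omega^\infty$ is the equilibrium
measure of $Y$. In all cases $\omega^p$ has finite energy, and there is a
constant $c>0$ such that
\begin{equation}\label{bal}
\int\Gamma(y,z)\,d\omega^p(z)=c\,\Gamma(y,p)
\end{equation}
for all $y\in Y$ outside a set of capacity zero.

The domain is uniform if any $y,y'\in\Omega$ are joined in $\Omega$ by a curve
of length at most $C|y-y'|$ whose points $z$ satisfy
$\dist(z,Y)\ge c\min(|z-y|,|z-y'|)$. It has the capacity density condition if
the capacity of $B(y,r)\setminus\Omega$ is at least $cr^{n-2}$ for $y\in Y$ and
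$r<\diam Y$. The complement of a compact $\sigma$-set with $n-2<\sigma<n-1$ is
a domain with both properties (\cite{DFM}; see \cite[Section 2]{To}).

\subsection*{The main theorem}

\begin{theorem}\label{main}
Let $\mu\in U_s\cap L_t$, where $0<t\le s<\infty$, and let $n$ be an integer
with
$$
n>\max(2\dim_NX,\ s+2).
$$
Fix an operator ${\cal L}$ as above, a continuous map $g:X\to\rr^n$, and a pole
$p\in\rr^n\cup\{\infty\}$ outside $g(X)$. Then $g$ is a uniform limit of
quasisymmetric embeddings $f:X\to\rr^n$ with the following properties.
\begin{enumerate}
\item[{\bf (a)}] For some $\sigma\in(n-2,n-1)$ we have
$|f(x)-f(y)|^\sigma\approx\mu(B(x,d(x,y)))$, and $f_*\mu$ is a $\sigma$-measure
on $f(X)$.
\item[{\bf (b)}] $f_*\mu$ is the harmonic measure $\omega^p$ of
$\rr^n\setminus f(X)$.
\end{enumerate}
\end{theorem}

The condition on $n$ is discussed in Section 4. The theorem gives the
characterization announced above.

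\begin{corollary}\label{char}
For a probability measure $\mu$ on a compact pseudo-metric space $X$, the
following are equivalent.
\begin{enumerate}
\item[{\bf (i)}] $\mu\in U_s\cap L_t$ for some $0<t\le s<\infty$.
\item[{\bf (ii)}] There are $n\ge3$, a uniform domain $\Omega\subset\rr^n$ with
the capacity density condition, and a quasisymmetric map of $X$ onto
$\partial\Omega$ which carries $\mu$ to a harmonic measure of $\Omega$ for the
Laplacian.
\end{enumerate}
\end{corollary}

Theorems \ref{BGthm} and \ref{main} together give a statement about spaces
alone.

\begin{corollary}\label{nodrop}
If $\Lambda(X)>0$ and $n>\max(2\dim_NX,\Upsilon(X)+2)$, then $X$ is
quasisymmetrically equivalent to a $\sigma$-set in $\rr^n$ on which harmonic
measure is comparable to ${\cal H}^\sigma$.
\end{corollary}

The proof uses only the size and the continuity of $\Gamma$.

\begin{definition}
Let $V\subset\rr^n$ be open. A kernel of order $\beta$ on $V$ is a function
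$K(y,z)$, defined for distinct $y,z\in V$, such that
$K(y,z)\approx|y-z|^{-\beta}$ and, for some $\gamma\in(0,1]$,
\begin{equation}\label{holder}
|K(y,z)-K(y',z')|\le
C\,\frac{(|y-y'|+|z-z'|)^\gamma}{\min(|y-z|,|y'-z'|)^{\beta+\gamma}} .
\end{equation}
\end{definition}

\begin{theorem}\label{kernel}
Let $\mu$ be an $s$-measure on $X$, let $n>2\dim_NX$ and $0<s<\beta<n$, and let
$K$ be a kernel of order $\beta$ on $V\subset\rr^n$. Given a continuous map
$g:X\to V$ and $\tau>0$, there is $\sigma_0>\beta$ with the following property.
For every $\sigma\in(\beta,\sigma_0)$ there are a map $f:X\to V$ and a finite
constant $E$ such that $|f-g|<\tau$,
$$
|f(x)-f(y)|\approx d(x,y)^{s/\sigma},
$$
and
$$
\int_XK(f(x),f(y))\,d\mu(y)=E\qquad\mbox{for every }x\in X .
$$
\end{theorem}

\section{Proof of the theorem}

We first reduce everything to Theorem \ref{kernel}. Then we prove a lemma which
carries an embedding from one scale to the next. Finally we iterate the lemma,
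letting the potential decide the size of each step.

\subsection{The elementary reductions}

The first proposition is the deformation of a metric by a doubling measure, due
to David and Semmes (\cite{DS}; see \cite[Chapter 14]{He}). We include the
proof because we need the exponent.

\begin{proposition}\label{deform}
Let $\mu\in U_s\cap L_t$ with $t>0$, and put $W(x,y)=\mu(B(x,d(x,y)))$. There
is a metric $D\approx W^{1/s}$ on $X$. The identity from $(X,d)$ to $(X,D)$ is
quasisymmetric, and $\mu$ is an $s$-measure for $D$.
\end{proposition}

\demo{Proof}
By doubling, $W(x,y)\approx W(y,x)$. Let $D(x,y)$ be the infimum of
$$
\sum_i\big(W(x_i,x_{i+1})+W(x_{i+1},x_i)\big)^{1/s}
$$
over all finite chains from $x_0=x$ to $y$. Then $D\le CW^{1/s}$. For the
converse, let $R=d(x,y)>0$ and let $l$ be the first index with $d(x,x_l)\ge R$.
For $i<l$ put $R_i=\min(R,d(x_i,x_{i+1}))$. Since $\mu\in U_s$,
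$$
W(x_i,x_{i+1})\ge c(R_i/R)^s\mu(B(x_i,2R))\ge c(R_i/R)^sW(x,y).
$$
As $\sum_{i<l}R_i\ge R$, we get $D\ge cW^{1/s}$.

If $d(x,y)=k\,d(x,z)$, then (\ref{two}) gives
$D(x,y)\le C\max(k,k^{t/s})D(x,z)$, which is quasisymmetry.

Finally let $0<v<1$, and let $R$ be the supremum of the radii with
$\mu(B(x,R))\le v$. It is positive because $t>0$. The set
$\{y:W(x,y)\le v\}$ lies between $B(x,R)$ and $B(x,2R)$, and
$\mu(B(x,R))\le v<\mu(B(x,2R))$. By doubling its measure is comparable to $v$.
Hence $\mu$ is an $s$-measure for $D$. \qed

\demo{Proof that Theorem \ref{kernel} implies Theorem \ref{main}}
Replace $d$ by $D$, scaled to have diameter $1$. This does not change the
Nagata dimension. Let $V$ be a bounded neighbourhood of $g(X)$ whose closure
misses $p$, and put
$$
K(y,z)=\Gamma(y,z)/\Gamma(y,p).
$$
The function $\Gamma$ satisfies (\ref{holder}) with $\beta=n-2$. When
$|y-y'|+|z-z'|\le|y-z|/4$ this is the De Giorgi--Nash estimate in each
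variable, and otherwise it follows from the size of $\Gamma$. On $V$, the
function $\Gamma(\cdot,p)$ is H\"older continuous and bounded above and below.
So $K$ is a kernel of order $n-2>s$.

Apply Theorem \ref{kernel} with some $\sigma<n-1$. The map $f$ is
quasisymmetric and satisfies {\bf (a)}. The potential of $\nu=f_*\mu$ equals
$E\,\Gamma(\cdot,p)$ everywhere on $f(X)$, so $\nu$ has finite energy. Measures
of finite energy do not charge sets of capacity zero. By (\ref{bal}), the
signed measure $c\nu-E\omega^p$ therefore has energy zero, and so it vanishes.
Both $\nu$ and $\omega^p$ have mass one, hence $\nu=\omega^p$. \qed

\demo{Proof of Corollary \ref{char}}
Some power of a pseudo-metric is comparable to a metric (\cite{MS}). Passing to
this metric affects neither {\bf (i)} nor {\bf (ii)}. Then {\bf (i)} implies
{\bf (ii)} by Theorem \ref{main}.

Assume {\bf (ii)}. The harmonic measure of $\Omega$ is doubling (\cite{JK},
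\cite{AH}; see \cite[Section 2]{To}). Also $Y=\partial\Omega$ is uniformly
perfect. Indeed, suppose that $y\in Y$, that $r<R<\frac12\diam Y$, and that the
annulus $\{r<|z-y|<R\}$ misses $Y$. Since $\Omega$ is connected, it meets the
annulus, and so contains it. The capacity density condition then forces
$r\ge cR$.

Quasisymmetric maps preserve doubling measures and uniform perfectness. A
doubling measure lies in some $U_s$, and on a uniformly perfect space it also
lies in some $L_t$ with $t>0$ (for these facts see \cite{DS}, \cite{He}). \qed

\subsection{The main lemma}

From now on the hypotheses of Theorem \ref{kernel} are in force. Put
$\ell=\dim_NX$ and $\alpha=s/\beta<1$, and choose $C_\mu\ge1$ with
\begin{equation}\label{reg}
C_\mu^{-1}r^s\le\mu(B(x,r))\le C_\mu r^s .
\end{equation}
The left inequality holds for $r\le1$ and the right one for all $r$. In this
subsection the constants $C,c$ depend only on $n,s,\beta,\ell,C_\mu$ and the
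constant $c_0$ of Definition \ref{nagata}.

An $r$-net is a maximal set of points at mutual distances at least $r$. By
(\ref{reg}), if $r\le1\le R$, a ball of radius $Rr$ contains at most $CR^s$
points of an $r$-net of $X$. For each such net $S$ we fix a Borel partition of
$X$ into cells $X_v\subset B(v,r)$, $v\in S$.

We use the local lemma (\cite{EL}) in the following form. Consider finitely
many events, each determined by some members of a family of independent random
variables. Suppose that each event has probability at most $P$ and shares
variables with at most $Q$ others. If $4P(Q+1)\le1$, then with positive
probability none of the events occurs.

Let $\kappa=(n-\beta)/2$. We shall choose a large number $A$, and after it a
large integer $m$. For $0\le j\le m$ put
$$
h_j=A^{-j},\qquad r_j=A^{-(n+\kappa m+\beta j)/s},\qquad
N_j=A^{n+\kappa(m-j)},
$$
and let
$$
w_j=N_jr_j^s=A^{-(\beta+\kappa)j},\qquad M=1/r_0,\qquad a=8r_m .
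$$
Note that
\begin{equation}\label{param}
N_j\ge N_m=A^n,\qquad
\frac{h_{j+1}}{r_{j+1}}=A^{\beta/s-1}\,\frac{h_j}{r_j},\qquad
h_m=(Ma/8)^\alpha .
\end{equation}

\begin{definition}
Let $0<\delta\le1$, $f:X\to\rr^n$ and $\rho:X\to(0,\infty)$. The pair
$(f,\rho)$ is admissible at scale $\delta$ if
\begin{align*}
\rho(x)&\le2\rho(y)&&\mbox{for }d(x,y)\le10\delta,\\
|f(x)-f(y)|&\le M\rho(x)\,d(x,y)/\delta&&\mbox{for }d(x,y)\le\delta .
\end{align*}
\end{definition}

Here $\rho(x)$ is, up to a constant, the distance by which we may still move
$f(x)$. Dividing $d$ by $\delta$ and $\mu$ by $\delta^s$ preserves (\ref{reg})
and $c_0$, and makes the scale equal to $1$. The next proposition is stated in
these units. It spreads the image in $m$ steps, and the crowding left at the
end does not depend on $m$.

\begin{proposition}\label{spread}
If $A$ is large enough, independently of $m$, then for every pair $(f,\rho)$
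admissible at scale $1$ there are maps $g_0=f,g_1,\dots,g_m$ of $X$ into
$\rr^n$ such that:
\begin{enumerate}
\item[{\bf (a)}] $|g_{j+1}(x)-g_j(x)|\le Ch_j\rho(x)$.
\item[{\bf (b)}] $|g_j(x)-g_j(y)|\le h_j\rho(x)\,d(x,y)/r_j$ for $d(x,y)\le1$.
\item[{\bf (c)}] For $x\in X$, $z\in\rr^n$ and $R\ge1$, an $r_j$-net has at
most $CR^nN_j$ points $v\in B(x,3)$ with $|g_j(v)-z|\le Rh_j\rho(x)$.
\end{enumerate}
\end{proposition}

\demo{Proof}
We construct the maps inductively so that {\bf (a)}, {\bf (b)} and
\begin{equation}\label{load}
\mu\{y\in B(x,1):|g_j(y)-z|\le h_j\rho(x)\}\le C_\mu w_j,
\qquad x\in X,\ z\in\rr^n,
\end{equation}
hold. For $j=0$, {\bf (b)} is admissibility and (\ref{load}) follows from
(\ref{reg}).

Let us see first that {\bf (b)} and (\ref{load}) imply {\bf (c)}. Cover
$B(x,4)$ by $C$ unit balls centred in it. Cover the closed Euclidean ball of
centre $z$ and radius $(R+1)h_j\rho(x)$ by $CR^n$ balls of radius
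$h_j\rho(x)/2$. Then (\ref{load}) gives
$$
\mu\{y\in B(x,4):|g_j(y)-z|\le(R+1)h_j\rho(x)\}\le CR^nw_j .
$$
By {\bf (b)} this set contains the disjoint balls $B(v,r_j/2)$, where $v$ runs
over the points counted in {\bf (c)}. Each of them has measure at least
$cr_j^s$, and {\bf (c)} follows.

Suppose now that $g_j$ has been constructed and $j<m$. Let $S$ be an $r_j$-net,
and for $v\in S$ let
$$
\varphi_v(y)=\min\big(1,\max(0,2-d(y,v)/r_j)\big).
$$
Take independent random vectors $\xi_v$, uniformly distributed in the unit ball
of $\rr^n$, and put
$$
g_{j+1}=g_j+h_j\sum_{v\in S}\rho(v)\varphi_v\,\xi_v .
$$
At most $C$ terms are nonzero at any point. So for every outcome {\bf (a)}
holds, and
$$
|g_{j+1}(x)-g_{j+1}(y)|\le Ch_j\rho(x)\,d(x,y)/r_j,\qquad d(x,y)\le1 .
$$
Since $\beta>s$, (\ref{param}) gives {\bf (b)} for $j+1$ when $A$ is large.

It remains to find an outcome for which (\ref{load}) holds for $j+1$. Let $e$
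run over a $1$-net of $X$, and for each $e$ let $z$ run over an
$h_{j+1}\rho(e)$-net of $\rr^n$. Every set to be estimated is contained in one
of the sets
$$
G(e,z)=\{y\in B(e,2):|g_{j+1}(y)-z|\le3h_{j+1}\rho(e)\}.
$$
So it is enough to avoid all the events $\mu(G(e,z))>w_{j+1}$.

Fix $(e,z)$ and put
$$
Z_v=\frac{\mu(G(e,z)\cap X_v)}{C_\mu r_j^s}\in[0,1].
$$
By {\bf (a)} and {\bf (b)}, $Z_v$ vanishes for every outcome unless
$v\in B(e,3)$ and $|g_j(v)-z|\le Ch_j\rho(e)$. Call such points $v$ relevant
for $(e,z)$. By {\bf (c)} there are at most $CN_j$ of them.

If $y\in X_v$, then $\varphi_v(y)=1$. Hence, given all the variables except
$\xi_v$, the point $g_{j+1}(y)$ is uniformly distributed in a ball of radius
$h_j\rho(v)$. It follows that $\EE Z_v\le CA^{-n}$, and so
$$
\sum_v\EE Z_v\le CN_jA^{-n}.
$$
The event to be avoided is $\sum_vZ_v>C_\mu^{-1}N_jA^{-n+\kappa}$.

The variable $Z_v$ depends only on the $\xi_{v'}$ with $d(v,v')<3r_j$. Split
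$S$ into $C$ classes, each of them $6r_j$-separated. Within one class the $Z_v$
are independent, and the inequality $\exp(u)\le1+2u$ on $[0,1]$ gives
$\EE\exp(\sum Z_v)\le\exp(2\sum\EE Z_v)$. If the event occurs, the sum over
some class exceeds $cN_jA^{-n+\kappa}$. By Markov's inequality, for large $A$
the event has probability at most
$$
C\exp\big(CN_jA^{-n}-cN_jA^{-n+\kappa}\big)\le C\exp\big(-c'N_j^{\kappa/n}\big).
$$
In the last step we used $A\le N_j^{1/n}$.

We discard the pairs $(e,z)$ with no relevant point, and finitely many remain.
Each remaining event is determined by at most $CN_j$ variables. Each point of
$S$ is relevant for at most $CA^n$ pairs, so each variable enters at most
$CA^n\le CN_j$ events. Thus we may take $Q=CN_j^2$. Since $N_j\ge A^n$, the
condition of the local lemma holds for large $A$, whatever $j$ and $m$ are.
\qed

We fix such an $A$. One more random step, which uses the Nagata dimension,
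separates the points.

\begin{lemma}\label{step}
There is a constant $C_1$, independent of $m$, with the following property. Let
$H\ge1$, and let $m$ be large enough, depending on $H$. Then for every
$\delta\in(0,1]$ and every pair $(f,\rho)$ admissible at scale $\delta$ there
is $F:X\to\rr^n$ such that:
\begin{enumerate}
\item[{\bf (a)}] $|F(x)-f(x)|\le C_1\rho(x)$.
\item[{\bf (b)}] $|F(x)-F(y)|\le\frac12Ma^\alpha\rho(x)\,d(x,y)/(a\delta)$ for
$d(x,y)\le\delta$.
\item[{\bf (c)}] $|F(x)-F(y)|\ge Ha^\alpha\rho(x)$ for
$a\delta\le d(x,y)\le\delta$.
\end{enumerate}
\end{lemma}

\demo{Proof of the lemma}
We may take $\delta=1$. Let $g_m$ be given by Proposition \ref{spread}, and
write $r=r_m$ and $h=h_m$.

Take a cover of $X$ by nonempty sets $U$ as in Definition \ref{nagata}, and
choose points $x_U\in U$. A ball of radius $3r$ is covered by $C$ balls of
radius $c_0r$, so it meets at most $C$ of the sets. In particular the cover is
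finite. Divide the functions $\max(0,c_0r-\dist(\cdot,U))$ by their sum, which
is at least $c_0r$. This gives a partition of unity by $C/r$-Lipschitz
functions $\varphi_U$. At most $\ell+1$ of them are nonzero at any point, and
$\varphi_U$ vanishes outside $B(x_U,2r)$. With independent vectors $\xi_U$,
uniform in the unit ball, put
$$
p_U=g_m(x_U)+h\rho(x_U)\xi_U,\qquad F=\sum_U\varphi_U\,p_U .
$$

If $d(x,x_U)<3r$, then $|p_U-g_m(x)|\le Ch\rho(x)$ by Proposition
\ref{spread}{\bf (b)}. Hence $|F-g_m|\le Ch\rho$. Adding the estimates in
Proposition \ref{spread}{\bf (a)}, we get {\bf (a)}. Next,
\begin{equation}\label{lipF}
|F(x)-F(y)|\le Ch\rho(x)\,d(x,y)/r,\qquad d(x,y)\le1 .
\end{equation}
For $d(x,y)\le r$ this follows from
$$
F(x)-F(y)=\sum_U(\varphi_U(x)-\varphi_U(y))(p_U-g_m(x)).
$$
For $d(x,y)>r$ it follows by comparing $F$ with $g_m$. These estimates hold for
every outcome.

Let $S$ be an $r$-net and let $0<\theta<1$. For $v,v'\in S$ with
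$6r\le d(v,v')\le2$, consider the event
\begin{equation}\label{bad}
\dist(F(X_v),F(X_{v'}))\le\theta h\rho(v).
\end{equation}
The set $F(X_v)$ is contained in a union of at most $C$ simplices. Each is
spanned by at most $\ell+1$ of the points $p_U$ with $x_U\in B(v,3r)$, and has
diameter at most $Ch\rho(v)$. The same holds for $v'$, with a disjoint set of
indices $U$.

Fix one simplex of each kind, and a $\theta$-net in the barycentric coordinates
of each. This gives at most $C\theta^{-2\ell}$ pairs of random points. If the
simplices come within $\theta h\rho(v)$ of each other, then one of these pairs
is at distance at most $C\theta h\rho(v)$. In a given pair, the first point has
a coordinate of size at least $1/(\ell+1)$. Conditioning on all the variables
except the corresponding $\xi_U$, we see that the pair is that close with
probability at most $C\theta^n$. So (\ref{bad}) has probability at most
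$C\theta^{n-2\ell}$.

The event (\ref{bad}) is impossible unless $|g_m(v)-g_m(v')|\le Ch\rho(v)$, and
we keep only such pairs $(v,v')$. By Proposition \ref{spread}{\bf (c)}, each
point of $S$ belongs to at most $CN_m=CA^n$ of them. Two events share a
variable only if a point of one pair is within $6r$ of a point of the other.
Thus $Q\le CA^n$. Since $n>2\ell$, we can choose $\theta$, depending on $A$ but
not on $m$, so that the local lemma applies.

Fix an outcome which avoids all the events. If $x\in X_v$, $y\in X_{v'}$ and
$a\le d(x,y)\le1$, then $6r\le d(v,v')\le2$, and so
\begin{equation}\label{sepF}
|F(x)-F(y)|\ge\tfrac12\theta h\rho(x).
\end{equation}
Finally, $h=(Ma/8)^\alpha$ and $r=a/8$, while $M\to\infty$ as $m\to\infty$.
Since $0<\alpha<1$, the estimates (\ref{lipF}) and (\ref{sepF}) imply {\bf (b)}
and {\bf (c)} for large $m$. \qed

\subsection{Proof of Theorem \ref{kernel}}

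Decreasing $\tau$, we may assume that $V$ contains the $\tau$-neighbourhood of
$g(X)$. Choose a Lipschitz map $f_0$ with $|f_0-g|<\tau/2$, and put
$\eta=\tau/(4C_1)$ and $H=12C_1+1$. As $m\to\infty$ we have $M\to\infty$ and
$a\to0$. Fix $m$ so large that Lemma \ref{step} holds, that $f_0$ is
$M\eta$-Lipschitz, and that, with $b=2a^\alpha$,
\begin{equation}\label{small}
2^\beta b^\gamma\le\tfrac12,\qquad a\le\tfrac1{10},\qquad
C_\mu^2(2a)^s\le\tfrac12 .
\end{equation}
In particular $b\le1/2$ and $a\le b^\gamma$. Let $\delta_k=a^k$. From now on
the constants may depend on $K$ and on all the choices made so far.

The construction is steered by positive functions $q_k$ on $X$. We call a
finite or infinite sequence $q_0=1,q_1,q_2,\dots$ {\em slow} if, for $k\ge1$,
\begin{equation}\label{slow}
2^{-\beta}\le\frac{q_k(x)}{q_{k-1}(x)}\le2^\beta,\qquad\mbox{and}\qquad
q_k(x)\le2^\beta q_k(y)\ \mbox{ for }d(x,y)\le10\delta_k .
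\end{equation}
Given a slow sequence, put
$$
\rho_k=\eta\,\delta_k^\alpha\,q_k^{-1/\beta},\qquad\mbox{so that}\qquad
\delta_k^s\rho_k^{-\beta}=\eta^{-\beta}q_k .
$$
Then $\frac12a^\alpha\rho_k\le\rho_{k+1}\le b\rho_k$, and
$\rho_k(x)\le2\rho_k(y)$ for $d(x,y)\le10\delta_k$.

The pair $(f_0,\rho_0)$ is admissible at scale $\delta_0$. If $(f_k,\rho_k)$ is
admissible at scale $\delta_k$, let $f_{k+1}$ be a map given by Lemma
\ref{step}. By part {\bf (b)} of the lemma, $(f_{k+1},\rho_{k+1})$ is
admissible at scale $\delta_{k+1}$ for any $q_{k+1}$ satisfying (\ref{slow}).
It is essential that $f_{k+1}$ is constructed from $q_0,\dots,q_k$ only, so
that we may look at it before choosing $q_{k+1}$.

By part {\bf (a)} of the lemma,
\begin{equation}\label{tail}
|f_i(x)-f_k(x)|\le2C_1\rho_k(x),\qquad i\ge k .
\end{equation}
So all the maps are within $\tau$ of $g$ and take their values in $V$. If the
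sequence is infinite, they converge uniformly to a map $f_\infty$, and in what
follows we then allow $i=\infty$.

Let $\chi_k(x,y)=\min(1,\max(0,d(x,y)/\delta_k-1))$ and
$\zeta_j=\chi_{j+1}-\chi_j$. Then $0\le\zeta_j\le1$, and
$\sum_{j\ge0}\zeta_j(x,y)=1$ for $x\ne y$. The function $\zeta_j$ vanishes
unless $\delta_{j+1}<d(x,y)<2\delta_j$, and it equals $1$ when
$2\delta_{j+1}\le d(x,y)\le\delta_j$. By (\ref{reg}) and (\ref{small}),
$\int\zeta_j(x,y)\,d\mu(y)\approx\delta_j^s$. For $j<i$ define
$$
P_j^i(x)=\int K(f_i(x),f_i(y))\,\zeta_j(x,y)\,d\mu(y),\qquad
u_k=\sum_{j<k}P_j^k .
$$
Thus $u_k$ is the part of the potential that can be seen at stage $k$, and
$u_0=0$.

\begin{proposition}\label{pot}
If $j<i$ and $\zeta_j(x,y)>0$, then
\begin{equation}\label{distance}
|f_i(x)-f_i(y)|\approx\rho_j(x).
\end{equation}
Moreover, there is $C_2\ge1$ such that, whenever the terms are defined:
\begin{enumerate}
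\item[{\bf (a)}] $C_2^{-1}q_j\le P_j^i\le C_2q_j$ for $j<i$.
\item[{\bf (b)}] $\sum_{j<k}|P_j^i-P_j^k|\le C_2q_k$ for $i\ge k$.
\item[{\bf (c)}] $|u_{k+1}(x)-u_{k+1}(x')|\le C_2q_k(x)$ for
$d(x,x')\le10\delta_{k+1}$.
\end{enumerate}
All the constants are the same for all slow sequences.
\end{proposition}

\demo{Proof}
Let $\delta_{j+1}\le d(x,y)\le\delta_j$. By Lemma \ref{step},
$$
Ha^\alpha\rho_j(x)\le|f_{j+1}(x)-f_{j+1}(y)|\le C\rho_j(x).
$$
By (\ref{tail}), the later steps change this distance by at most
$$
2C_1\big(\rho_{j+1}(x)+\rho_{j+1}(y)\big)\le12C_1a^\alpha\rho_j(x).
$$
The choice of $H$ gives (\ref{distance}). If $\delta_j<d(x,y)<2\delta_j$, then
$j\ge1$, and we apply this with $j-1$ in place of $j$. Part {\bf (a)} follows,
since $P_j^i\approx\delta_j^s\rho_j^{-\beta}$.

For {\bf (b)}, let $j<k$ and $y\in B(x,2\delta_j)$. By (\ref{tail}),
$$
|f_i(y)-f_k(y)|\le2C_1b^{k-j}\rho_j(y)\le4C_1b^{k-j}\rho_j(x).
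$$
This applies to $y=x$ as well. From (\ref{holder}) and (\ref{distance}) we get
$$
|P_j^i(x)-P_j^k(x)|\le Cb^{\gamma(k-j)}q_j(x)
\le C(2^\beta b^\gamma)^{k-j}q_k(x),
$$
and by (\ref{small}) we can sum over $j$.

For {\bf (c)}, let $j\le k$. We have $d(x,x')\le\delta_k$, so
$\rho_j(x')\approx\rho_j(x)$, and Lemma \ref{step}{\bf (b)} gives
$$
|f_{k+1}(x)-f_{k+1}(x')|\le C\rho_k(x)\le Cb^{k-j}\rho_j(x).
$$
Write $K\zeta$ and $K'\zeta'$ for the integrands of $P_j^{k+1}(x)$ and
$P_j^{k+1}(x')$. Then
$$
|K\zeta-K'\zeta'|\le|K-K'|\min(\zeta,\zeta')+K(\zeta-\zeta')^++K'(\zeta'-\zeta)^+ .
$$
Wherever one of these three terms is nonzero, (\ref{distance}) applies to the
kernels that appear in it. Also
$|\zeta-\zeta'|\le Ca^{k-j}\le Cb^{\gamma(k-j)}$. Hence the right side is at
most $Cb^{\gamma(k-j)}\rho_j(x)^{-\beta}$, and it vanishes outside
$B(x,3\delta_j)$. Therefore
$$
|P_j^{k+1}(x)-P_j^{k+1}(x')|\le Cb^{\gamma(k-j)}q_j(x),
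$$
and we sum as before. \qed

We now choose the sequence. Put $T=4C_2^2$. Let $\psi$ be the continuous
function which equals $1$ on $(-\infty,2]$, equals $T$ on $[3,\infty)$, and is
affine on $[2,3]$. For a small $\varepsilon>0$ put $\lambda=1-\varepsilon$ and
$E=2C_2/\varepsilon$, and define recursively
\begin{equation}\label{rule}
v_k=\frac{\varepsilon\,(E-u_k)}{C_2\lambda^k},\qquad q_k=\lambda^k\psi(v_k).
\end{equation}
Then $v_0=2$, $q_0=1$ and $\lambda^k\le q_k\le T\lambda^k$. The rule says that
where the potential lags behind, the next pieces of the image are made smaller,
so that they contribute more.

\demo{First claim}
{\em If $\varepsilon$ is small enough, (\ref{rule}) defines an infinite slow
sequence.}

\demo{Proof}
Suppose that $q_0,\dots,q_k$ is slow. Then $f_{k+1}$, $u_{k+1}$ and $q_{k+1}$
are defined. Parts {\bf (a)} and {\bf (b)} of Proposition \ref{pot} give
$|u_{k+1}-u_k|\le2C_2q_k$. From this and part {\bf (c)} we get, for
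$d(x,x')\le10\delta_{k+1}$,
$$
|\lambda v_{k+1}-v_k|\le2T\varepsilon,\qquad
\lambda|v_{k+1}(x)-v_{k+1}(x')|\le T\varepsilon .
$$
Assume that $\varepsilon\le1/2$. The function $\psi$ is $T$-Lipschitz, and
$\psi(v)=\psi(\lambda v)$ unless $0\le v\le6$. So
$|\psi(v)-\psi(\lambda v)|\le6T\varepsilon$ for all real $v$. Consequently
$$
|\psi(v_{k+1})-\psi(v_k)|\le8T^2\varepsilon,\qquad
|\psi(v_{k+1}(x))-\psi(v_{k+1}(x'))|\le2T^2\varepsilon .
$$
Since $\psi\ge1$, (\ref{slow}) holds for $k+1$ if $\varepsilon$ is small in
terms of $T$ and $\beta$. Neither of these depends on $\varepsilon$ or $k$, and
the claim follows.

\medskip
Let $f=f_\infty$, and assume also that $T\varepsilon\le1/4$.

\demo{Second claim}
{\em For every $x\in X$ we have $\sum_{j\ge0}P_j^\infty(x)=E$.}

\demo{Proof}
Fix $x$, and put
$$
t_k=\frac{\varepsilon}{C_2\lambda^k}\Big(E-\sum_{j<k}P_j^\infty(x)\Big),\qquad
p_k=\frac{P_k^\infty(x)}{C_2\lambda^k}.
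$$
Then $t_0=2$ and $\lambda t_{k+1}=t_k-\varepsilon p_k$, that is,
\begin{equation}\label{rec}
t_{k+1}-t_k=\frac\varepsilon\lambda\,(t_k-p_k).
\end{equation}
By Proposition \ref{pot} with $i=\infty$,
$$
|t_k-v_k(x)|\le T\varepsilon\le\tfrac14,\qquad
C_2^{-2}\psi(v_k(x))\le p_k\le\psi(v_k(x)).
$$

We show by induction that $1\le t_k\le4$. If this holds for $k$, then $t_k$ and
$p_k$ both lie in $[0,T]$, so $|t_{k+1}-t_k|\le1/2$ by (\ref{rec}). This
settles the case $3/2\le t_k\le7/2$. If $t_k<3/2$, then $\psi(v_k(x))=1$, so
$p_k\le1\le t_k$ and $t_k\le t_{k+1}\le2$. If $t_k>7/2$, then $\psi(v_k(x))=T$,
so $p_k\ge4\ge t_k$ and $3\le t_{k+1}\le t_k$. This completes the induction.

Since $t_k$ is bounded and $\lambda^k\to0$, the claim follows.

\medskip
The measure $\mu$ has no atoms, so the second claim says that
$\int K(f(x),f(y))\,d\mu(y)=E$ for all $x$. By (\ref{tail}), $|f-g|<\tau$.
Finally, given $x\ne y$, choose $j$ with $\zeta_j(x,y)>0$. Then
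$d(x,y)\approx\delta_j$, and (\ref{distance}) gives
$$
|f(x)-f(y)|\approx\delta_j^\alpha\lambda^{-j/\beta}=\delta_j^{s/\sigma},
\qquad\mbox{where}\qquad
\frac s\sigma=\frac1\beta\Big(s-\frac{\log\lambda}{\log a}\Big).
$$
As $\varepsilon$ runs over all small positive numbers, $\sigma$ runs over an
interval $(\beta,\sigma_0)$. This proves Theorem \ref{kernel}, and with it
Theorem \ref{main}. \qed

\section{Examples}

We begin with the condition on $n$. Let $X$ be the $\ell$-skeleton of a simplex
of dimension $2\ell+2$, where $\ell\ge2$, with its normalized
$\ell$-dimensional measure. Theorem \ref{main} applies with $n=2\ell+1$. By the
van Kampen--Flores theorem (see \cite{Ma}), $X$ has no topological embedding in
$\rr^{2\ell}$. So the dimension given by the theorem is the least possible one
for these spaces.

The other condition, $n>s+2$, is always within one unit of a necessary
condition. Indeed, suppose that the conclusion of Theorem \ref{main} holds in
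$\rr^n$. Then $|f(x)-f(y)|$ is a metric quasisymmetrically equivalent to $d$,
and for this metric $\mu\in U_\sigma$ with $n>\sigma+1$.

Next we list some spaces. Bylund and Gudayol consider the union of two Cantor
sets, of dimensions $\log2/\log3$ and $\log2/\log9$, which touch at one point.
Each measure in $U_s\cap L_t$ on this set with $0<t\le s<1$ is a harmonic
measure in $\rr^3$. The circle, the Sierpi\'nski gasket and the Sierpi\'nski
carpet are $s$-sets with $s<2$. They therefore have Ahlfors regular
quasisymmetric copies in $\rr^4$ on which harmonic measure is comparable to
Hausdorff measure. Every compact Riemannian manifold of dimension $\ell\ge2$
has such a copy in $\rr^{2\ell+1}$, with harmonic measure equal to the image of
the normalized volume.

For a pseudo-metric example, take the unit sphere of $\cc^N$ with
$d(z,w)=|1-\langle z,w\rangle|$. Here $d^{1/2}$ is a metric, and for this
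metric the normalized surface measure is a $2N$-measure. It is thus a harmonic
measure in $\rr^{4N+1}$. Every other doubling probability measure on this space
is a harmonic measure in some $\rr^n$.

Theorem \ref{kernel} also applies to the kernel $|y-z|^{\varrho-n}$ of the
fractional Laplacian of order $\varrho\in(0,2)$. If $\mu\in U_s\cap L_t$ with
$t>0$, and $n>\max(2\dim_NX,s+\varrho)$, the argument of Section 3.1 shows that
$\mu$ is the Riesz equilibrium measure of a quasisymmetric copy of $X$ in
$\rr^n$.

\smallskip

Our method gives only dimensions $\sigma$ close to $n-2$, and it does not cover
the plane, so it does not contain the theorem of \cite{CJT}. We do not know
whether, for a general space $X$, every $\sigma\in(n-2,n-1)$ can occur in
Theorem \ref{main}.

\begin{thebibliography}{DFM}

\bibitem[AH]{AH} H. Aikawa and K. Hirata, Doubling conditions for harmonic
measure in John domains, {\em Ann. Inst. Fourier} 58 (2008).

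\bibitem[As]{As} P. Assouad, Plongements lipschitziens dans $\rr^n$, {\em Bull.
Soc. Math. France} 111 (1983).

\bibitem[Az]{Az} J. Azzam, Dimension drop for harmonic measure on Ahlfors
regular boundaries, {\em Potential Anal.} 53 (2020).

\bibitem[BA]{BA} A. Beurling and L. Ahlfors, The boundary correspondence under
quasiconformal mappings, {\em Acta Math.} 96 (1956).

\bibitem[BG]{BG} P. Bylund and J. Gudayol, On the existence of doubling
measures with certain regularity properties, {\em Proc. Amer. Math. Soc.} 128
(2000).

\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes and C. Kenig, Completely singular
elliptic-harmonic measures, {\em Indiana Univ. Math. J.} 30 (1981).

\bibitem[CJT]{CJT} Y. Cai, C. Jeznach and X. Tolsa, A circular Cantor
construction without dimension drop for harmonic measure, arXiv:2610.15759.

\bibitem[Ca]{Ca} L. Carleson, On the support of harmonic measure for sets of
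Cantor type, {\em Ann. Acad. Sci. Fenn. Ser. A I Math.} 10 (1985).

\bibitem[DFM]{DFM} G. David, J. Feneuil and S. Mayboroda, Elliptic theory for
sets with higher co-dimensional boundaries, {\em Mem. Amer. Math. Soc.} 274
(2021).

\bibitem[DJJ]{DJJ} G. David, C. Jeznach and A. Julia, Cantor sets with
absolutely continuous harmonic measure, {\em J. \'Ec. polytech. Math.} 10
(2023); arXiv:2303.02055.

\bibitem[DM]{DM} G. David and S. Mayboroda, Good elliptic operators on Cantor
sets, {\em Adv. Math.} 383 (2021).

\bibitem[DS]{DS} G. David and S. Semmes, {\em Fractured fractals and broken
dreams}, Oxford University Press, 1997.

\bibitem[EL]{EL} P. Erd\H os and L. Lov\'asz, Problems and results on
3-chromatic hypergraphs and some related questions, in {\em Infinite and finite
sets}, North-Holland, 1975.

\bibitem[GG]{GG} M. Gromov and L. Guth, Generalizations of the
Kolmogorov--Barzdin embedding estimates, {\em Duke Math. J.} 161 (2012).

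\bibitem[GKL]{GKL} A. Gupta, R. Krauthgamer and J. R. Lee, Bounded geometries,
fractals, and low-distortion embeddings, {\em Proc. 44th FOCS}, 2003.

\bibitem[He]{He} J. Heinonen, {\em Lectures on analysis on metric spaces},
Springer, 2001.

\bibitem[JK]{JK} D. Jerison and C. Kenig, Boundary behavior of harmonic
functions in non-tangentially accessible domains, {\em Adv. Math.} 46 (1982).

\bibitem[JW]{JW} P. Jones and T. Wolff, Hausdorff dimension of harmonic
measures in the plane, {\em Acta Math.} 161 (1988).

\bibitem[LS]{LS} U. Lang and T. Schlichenmaier, Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions, {\em Int. Math. Res. Not.}
(2005).

\bibitem[LR]{LR} E. Le Donne and T. Rajala, Assouad dimension, Nagata
dimension, and uniformly close metric tangents, {\em Indiana Univ. Math. J.} 64
(2015).

\bibitem[LSW]{LSW} W. Littman, G. Stampacchia and H. Weinberger, Regular points
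for elliptic equations with discontinuous coefficients, {\em Ann. Scuola Norm.
Sup. Pisa} 17 (1963).

\bibitem[MS]{MS} R. Mac\'\i as and C. Segovia, Lipschitz functions on spaces of
homogeneous type, {\em Adv. Math.} 33 (1979).

\bibitem[Ma]{Ma} J. Matou\v sek, {\em Using the Borsuk--Ulam theorem},
Springer, 2003.

\bibitem[NN]{NN} A. Naor and O. Neiman, Assouad's theorem with dimension
independent of the snowflaking, {\em Rev. Mat. Iberoam.} 28 (2012).

\bibitem[Pe]{Pe} P. Perstneva, Good elliptic operators on snowflakes, 2025.

\bibitem[To]{To} X. Tolsa, The dimension of harmonic measure on some AD-regular
flat sets of fractional dimension, arXiv:2301.04084.

\bibitem[Vo]{Vo} A. Volberg, One phase problem for two positive harmonic
function: below the codimension 1 threshold, arXiv:2205.03687.

\bibitem[VK]{VK} A. Volberg and S. Konyagin, On measures with the doubling
condition, {\em Math. USSR-Izv.} 30 (1988).

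\end{thebibliography}

\end{document}
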